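\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathbf e}
\newcommand{\un}{{\underline n}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{On Blow-up without Shocks or Implosion for the Compressible Euler Equations on $\R^2$ and $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct solutions of the full compressible Euler equations in dimensions $d=2,3$ that lie in $H^s$ for some $s>d/2+1$ and break down in finite time without a shock or an implosion. The density stays bounded above and below, and the pressure gradient and the divergence of the velocity stay continuous. The vorticity and the entropy gradient become unbounded. As a corollary, Majda's continuation principle for totally linearly degenerate systems fails for $s$ close to $d/2+1$.
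\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The compressible Euler equation}

An inviscid gas with pressure $p$, velocity $u$ and entropy $\sigma$ evolves according to
\begin{equation}\label{E}
D_tp+K\Div u=0,\qquad D_tu+V\nabla p=0,\qquad D_t\sigma=0,\qquad D_t=\partial_t+u\cdot\nabla .
\end{equation}
The specific volume $V=1/\rho=V(p,\sigma)$ is a smooth positive function on an open set $\mathcal O\subset\R^2$, with $V_p<0$, and $K=-V/V_p$. An ideal gas has $V=(e^\sigma/p)^{1/\gamma}$. We write $U=(p,u,\sigma)$ and fix a constant state $U_*=(p_*,0,\sigma_*)$.

The classical local theory \cite{Kato,Majda,Taylor} says the following. Let $s>d/2+1$, and let the data belong to $U_*+H^s$, with $(p,\sigma)$ in a compact subset of $\mathcal O$. Then there is a unique maximal solution in $U_*+C([0,T_*);H^s)$. If $T_*<\infty$, either $(p,\sigma)$ leaves every compact subset of $\mathcal O$, or $\nabla U$ is unbounded. Lipschitz solutions are unique.

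Two kinds of breakdown are well understood. In a shock, $\nabla p$ and $\Div u$ become unbounded. In an implosion, the state itself does. Both are driven by compression.

\subsection{The entropy gradient and the vorticity}

The other part of $\nabla U$ is carried by the particles:
\[
D_t\nabla\sigma=-(\nabla u)^T\nabla\sigma,\qquad \curl(D_tu)=-V_\sigma\nabla\sigma\wedge\nabla p .
\]
Strain amplifies $\nabla\sigma$, and $\nabla\sigma$ creates vorticity, hence more strain.

\begin{question}
Can this feedback destroy an $H^s$ solution, $s>d/2+1$, while $\nabla p$ and $\Div u$ remain bounded?
\end{question}

\subsection{Statement of the Main Theorem}

Write $x=(x_h,x_d)$. We call a field \emph{symmetric} if it is invariant under $O(d-1)$ acting on $x_h$.

\begin{theorem}\label{Main}
Let $d\in\{2,3\}$. Let $(p_0,\sigma_0):\R^d\to\mathcal O$ be smooth, symmetric, and equal to $(p_*,\sigma_*)$ outside a ball. Assume that
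\begin{equation}\label{RT}
V_\sigma\,\nabla p_0\cdot\nabla\sigma_0>0\quad\text{at }x=0 .
\end{equation}
For every sufficiently small $T>0$ there are $s>d/2+1$ and $\theta_0\in H^s$ such that the $H^s$ solution of \eqref{E} with data $(p_0,0,\sigma_0+\theta_0)$ has lifespan $T$ and the following properties.
\begin{itemize}
\item[(i)] $U$, $\nabla p$ and $\Div u$ extend to bounded continuous functions on $[0,T]\times\R^d$, and $(p,\sigma)$ stays in a compact subset of $\mathcal O$.
\item[(ii)] As $t\to T$,
\[
\|\nabla\sigma\|_\infty\approx\|\nabla\rho\|_\infty\approx (T-t)^{-2},\qquad \|\nabla u\|_\infty\lesssim (T-t)^{-1},\qquad \limsup\|\curl u\|_\infty=\infty .
\]
\end{itemize}
\end{theorem}

\begin{remark}
Condition \eqref{RT} is the Rayleigh--Taylor instability condition. It can be met for every equation of state with $V_\sigma\not\equiv0$. The gas starts from rest, with a smooth pressure.
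\end{remark}

\begin{remark}
The number $s-d/2-1$ is small. We do not obtain $C^\infty$ data or isentropic solutions, and we do not show that the blow-up occurs for an open set of data.
\end{remark}

Majda \cite[p.~89]{Majda} conjectured that for totally linearly degenerate systems, $H^s$ solutions with $s>d/2+1$ typically exist globally unless the solution itself blows up. The standard example is the Chaplygin gas $p=P_0-A(\sigma)/\rho$, where $A>0$. It has $V_{pp}=0$, so every characteristic field is linearly degenerate. Theorem \ref{Main} applies when $A'\not\equiv0$, and it disproves the conjecture when read as a statement about all $H^s$ data.

\begin{corollary}
For $d=2,3$ there are a symmetrizable, totally linearly degenerate system of conservation laws, an exponent $s>d/2+1$, and an $H^s$ solution with finite lifespan that never leaves a compact subset of the state space.
\end{corollary}

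\subsection{Discussion of the Result and its Proof}

Our starting point is the work of Elgindi \cite{El} and of Elgindi, Ghoul and Masmoudi \cite{EGM} on incompressible flow. There the singularity is spread over very many scales, and each scale feels the larger ones only through their strain at the origin. The point of \cite{EGM} is that such a regime is stable after modulation. It therefore survives changes that are of lower order at the singular point, such as truncation or the addition of swirl. We treat compressibility as a change of this kind, since the local Mach number tends to zero at the singularity.

The profile of \cite{El,EGM} cannot be used, because it does not belong to $H^{d/2+1}$ and \eqref{E} is not well-posed in $C^{1,\alpha}$. We build a different one, for a Boussinesq-type model.

\subsubsection*{Linearized operator and modulation}

Our modulation parameter is the entropy gradient $\lambda(t)$ on one trajectory. Small-scale perturbations near this trajectory grow at the rate $N=\sqrt\lambda$. We add wave packets at dyadic scales, each of which increases $\log\lambda$ by a small amount $\eps$. The packets are tilted so that their growth slows down as $t\to T$. This traps the solution in the regime
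\[
N\approx \frac{m}{T-t},\qquad |\nabla u|\lesssim\frac1{T-t},
\]
with $m$ as large as we please. The instability then dominates all the distortion caused by the flow. This makes the initial packets summable in $H^s$, and it allows simple energy estimates.

\subsubsection*{Sound waves}

The usual high-order estimates for \eqref{E} lose a factor $\exp\int\|\nabla\sigma\|_\infty$, which here is exponential in $(T-t)^{-1}$. We prove an estimate with polynomial loss. We then insert the packets in finite groups, each at a scale so small that its Mach number beats this loss.

\subsection{Previous Works}

Breakdown for \eqref{E} in several dimensions goes back to Sideris \cite{Sid}. Shock formation is described in \cite{CM,LS,BSV}, and implosion in \cite{MRRS,CSV}. In \cite{CCSV} the vorticity blows up, but as a result of an implosion. For Chaplygin gases, global existence is known for several classes of small symmetric data \cite{Godin,HY}. We know of no earlier $H^s$ solution, $s>d/2+1$, that breaks down and satisfies (i).

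Much more is known for incompressible fluids. Elgindi and Pasqualotto \cite{EP} obtained $C^{1,\alpha}$ blow-up for the Boussinesq system on $\R^2$. The idea of using the buoyancy instability to overcome the distortion by the flow is theirs, and \cite{EP} is the closest precedent for Sections \ref{Boot}--\ref{Laws}. Constructions with discrete layers are due to C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}; see also \cite{BC}. Unforced blow-up from smooth data was obtained recently in \cite{OAI,ABC,SWZ} by correcting one exact solution to the next, as we also do. The introduction of \cite{SWZ} describes the corresponding Boussinesq results. These papers reach a higher regularity than ours, but they do not treat compressible flow. We use none of their theorems.

The plane waves below are the classical Kelvin waves \cite{CC}. Comparing the growth of the error with twice the growth of the linear mode is the argument of Guo and Strauss \cite{GS}. The choice of unknowns in Section \ref{Acoustic} follows M\'etivier and Schochet \cite{MS}.

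\subsection{Organization of the Paper}

Section \ref{Setup} introduces the model and the law for $\lambda$, and states the stability theorem. Section \ref{Boot} shows that the law traps $\lambda$ in a self-similar regime. Section \ref{Lin} estimates the packets, and Section \ref{Laws} derives the law for the nonlinear model. Section \ref{Acoustic} contains the high-order estimate for \eqref{E}. Section \ref{Final} completes the proof. The appendix contains some weighted bounds.

\subsection{Notation}

We put $\tau=T-t$ and let $\e$ be the vertical unit vector. Primes are time derivatives, and $\|\cdot\|$ is the $L^2(\R^d)$ norm. The parameters are chosen in the order
\[
m\gg1,\qquad \eps\ll1,\qquad T\ll1,\qquad k\gg1,
\]
and $\eta=\eps^{1/4}$. The numbers $m$ and $\eps$ depend only on $d$. Constants $C$ are independent of $m$ and $\eps$ in Section \ref{Boot}. They may depend on $m$ in Sections \ref{Lin} and \ref{Laws}. Elsewhere they may depend on everything except $k$, the indices $n,j$, and the parameter $\delta$.

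\section{The Setup}\label{Setup}

\subsection{The central trajectory}

For a smooth symmetric solution, the trajectory $X(t)$ that starts at the origin stays on the axis. There $\nabla p$ and $\nabla\sigma$ are vertical and $\nabla u$ is diagonal. Evaluate along $X(t)$ the functions
\[
\lambda=-\partial_d\sigma,\qquad D=\Div u,\qquad b=-V_\sigma\partial_dp .
\]
After replacing $\sigma$ by a nonzero constant multiple, \eqref{RT} lets us assume $b(0)=1$ and $\lambda(0)>0$. The equation for $\nabla\sigma$ gives
\begin{equation}\label{A}
\nabla u(t,X(t))=A:=\diag\Big(\frac{S+D}{d-1}\,\mathrm{Id}_{d-1},\,-S\Big),\qquad S:=\frac{\lambda'}\lambda .
\end{equation}
A \emph{background} is any triple $(\lambda,D,b)$ of smooth functions on $[0,T]$ with $\lambda>0$. We attach to it $A$ and $S$ as in \eqref{A}, and $N=\sqrt\lambda$.

\subsection{The model equation}

A perturbation $f=(v,\theta)$ of $(u,\sigma)$ at a very small scale should solve
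\begin{equation}\label{B}
\partial_tv+(Ax+v)\cdot\nabla v+Av+\nabla\pi=b\theta\e,\qquad
\partial_t\theta+(Ax+v)\cdot\nabla\theta=\lambda v_d,\qquad \Div v=0 .
\end{equation}
This system is invariant under $f\mapsto f^r:=rf(t,x/r)$. It preserves the class of symmetric fields that are odd in $x$, and we work in that class. A linear change of variables removes the term $Ax\cdot\nabla$. Hence, as for the Boussinesq system, $H^\infty$ solutions exist locally, are unique, and continue as long as $\nabla f$ is bounded.

\subsection{Wave packets}

Let $M'=AM$ with $M(T)=\mathrm{Id}$. Then $M=\diag(h\,\mathrm{Id}_{d-1},\Lambda^{-1})$, where
\[
\Lambda=\frac{\lambda(t)}{\lambda(T)},\qquad h=\big(\Lambda e^{-\int_t^TD}\big)^{\frac1{d-1}} .
\]
Put $\alpha=h\Lambda$. For $\xi\in\R^d$ let $\mu=\xi_d/|\xi_h|$ and $\nu=(-\mu\xi_h/|\xi_h|,1)$, so that $\nu\perp\xi$. Set
\[
I=|M\nu|^2=\Lambda^{-2}+\mu^2h^2=\Lambda^{-2}(1+\mu^2\alpha^2),
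\]
and define $\zeta(t;\mu)$ by
\begin{equation}\label{ODE}
\zeta'=y/I,\qquad y'=b\lambda(T)\Lambda^{-1}\zeta,\qquad \zeta(0)=1,\quad y(0)=0 .
\end{equation}
Then
\[
f_\xi=-\big(\zeta'M\nu,\ \lambda(T)\zeta\big)\,\frac{\sin(\xi\cdot M^{-1}x)}{\xi_d}
\]
solves the linearization of \eqref{B}. Indeed, the phase is transported by $Ax$, and the equation for $\theta$ is immediate. By \eqref{ODE}, the vector $(\zeta'M\nu)'+\zeta'AM\nu-b\lambda(T)\zeta\e$ is orthogonal to $M\nu$. It lies in the plane spanned by $(\xi_h,0)$ and $\e$, so it is parallel to $M^{-T}\xi$ and is absorbed by the pressure.

Fix a smooth symmetric $\chi\ge0$, $\chi\not\equiv0$, supported in $\{1\le\xi_d\le2,\ m\le\mu\le2m\}$. The \emph{packet} and the \emph{response} of the background are
\[
W=(W^v,W^\theta)=\eps\,\frac{\int\chi f_\xi\,d\xi}{\int\chi\,\zeta(T;\mu)\,d\xi},\qquad
Z(t)=\frac{\int\chi\,\zeta(t;\mu)\,d\xi}{\int\chi\,\zeta(T;\mu)\,d\xi}.
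\]
When $b>0$, the functions $\zeta,y,Z$ are nonnegative and nondecreasing. Moreover $Z(T)=1$, $W^v(0,\cdot)=0$, and
\begin{equation}\label{centre}
-\partial_dW^\theta(t,0)=\eps\lambda Z,\qquad -\partial_dW^v_d(t,0)=\eps Z' .
\end{equation}

\subsection{General Strategy}

By \eqref{centre}, adding a packet should increase $\log\lambda$ by about $\eps Z$. For a sequence of backgrounds $(\lambda_n,D_n,b_n)$, with associated $A_n,S_n,N_n,W_n,Z_n$, put
\[
\tau_n=\frac m{N_n(T)},\qquad w_n=\tau+\tau_n,\qquad \kappa_n=\frac{w_n}{\tau_n}.
\]

\begin{definition}
A finite or infinite sequence of backgrounds, indexed from $0$, is a \emph{cascade} if
\begin{gather}
T\le\tau_0,\qquad |S_0|,|D_n|\le\eta/\tau_0,\qquad |b_n-1|\le\tfrac1{100},\label{C1}\\
\log\frac{\lambda_{n+1}}{\lambda_n}=\eps Z_n+R_n,\qquad |R_n|+w_n|R_n'|\le\eta\eps\kappa_n^{-2}.\label{C2}
\end{gather}
\end{definition}

We will show that every cascade is self-similar up to constants, and that cascades can be realized, first by \eqref{B} and then by \eqref{E}.

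Let $U^0$ be the smooth solution with data $(p_0,0,\sigma_0)$, and give its background the index $0$. Since $\nabla u^0=O(t)$, for small $T\le\frac12$ we have
\begin{equation}\label{base}
T\le\tau_0,\qquad |S_0|,|D_0|\le\eta/(2\tau_0),\qquad |b_0-1|\le\tfrac1{200}.
\end{equation}

\subsection{Stability Theorem}

Put $\delta_1=\frac1{10}\min(1,\tau_0)$, $\delta_{j+1}=\delta_j^{32}$ and $\ell_j=\delta_j^k$.

\begin{theorem}\label{Stab}
If $k$ is large, there are $s>d/2+1$, an infinite cascade, integers $0=n_0<n_1<\cdots$, and symmetric solutions $U^j\in U_*+C([0,T];H^\infty)$ of \eqref{E} such that the following hold for $j\ge1$.
\begin{itemize}
\item[(a)] The background of $U^j$ is the one with index $n_j$, and $\delta_j/4\le\tau_{n_j}\le2\delta_j$.
\item[(b)] $U^j-U^{j-1}=(0,v^j,\theta^j)+\mathcal E^j$, where $\Div v^j=0$,
\[
\|(v^j,\theta^j)\|_\infty+\|\mathcal E^j\|_{W^{1,\infty}}\le\ell_j^{1/100},\qquad
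|\nabla v^j|\le C\sum\frac{\eps}{\kappa_n^2w_n},\qquad |\nabla\theta^j|\le C\sum\frac{\eps}{\kappa_n^2w_n^2},
\]
and the sums are over $n_{j-1}\le n<n_j$.
\item[(c)] $1+\|U^j-U_*\|_{H^3}\le\ell_j^{-2}$.
\item[(d)] $U^j(0)-U^{j-1}(0)=(0,0,\theta^j(0))$, and $\|\theta^j(0)\|_{H^s}\le C\delta_j^{1/32}$ for $j\geq2$.
\end{itemize}
\end{theorem}

\section{The bootstrap regime}\label{Boot}

Evaluating \eqref{C2} at $t=T$ gives $\log(\tau_n/\tau_{n+1})\in[\eps/3,\eps]$. Hence $\eps\kappa_n^{-1}\le C(w_n-w_{n+1})/w_n$, and for $a=1,2$,
\begin{equation}\label{sums}
\sum_{i<n}\frac\eps{\tau_i}\le\frac3{\tau_n},\qquad
\sum_{i<n}\frac{\eps}{\kappa_i^{2}w_i^a}\le\frac C{w_n^a},\qquad
\sum_{l\le i<n}\frac\eps{\kappa_i^{2}}\le C\log\frac{w_l}{w_n}.
\end{equation}

\begin{proposition}\label{trap}
There is $C_0=C_0(d)$ such that, if $m\ge C_0$ and $\eps$ is small, every cascade satisfies
\[
\frac m{C_0w_n}\le N_n\le\frac{C_0m}{w_n},\qquad |A_n|+|S_n|\le\frac{C_0}{w_n},\qquad Z_n+w_nZ_n'\le\frac{C_0}{\kappa_n^2},\qquad \lambda_l\le1.01\lambda_n\ \ (l\le n).
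\]
\end{proposition}

\begin{proof}
Let $J=74e^{10}$ and $B=2(Je^{4J+10})^{1/2}$, and assume $m\ge e^{4J}$. We prove by induction that
\begin{equation}\label{ind}
1-Z_n\le B\tau/\tau_n,\qquad Z_n\le2\kappa_n^{-\beta},
\end{equation}
where $\beta\in(0,1]$ is fixed in Step 3 in terms of $B$. Assume \eqref{ind} for all indices less than $n$.

\emph{Step 1: bounds on $\lambda_n$.} Summing \eqref{C2} and using $Z_i'\geq0$, \eqref{sums} and \eqref{ind}, we get for $l\le n$
\begin{equation}\label{near}
-\frac{4\eta\tau}{\tau_l}\le\log\frac{\lambda_l(T)}{\lambda_l(t)}\le\frac{4B\tau}{\tau_l},\qquad S_l\ge-\frac{C\eta}{w_l}.
\end{equation}
Given $t$, let $l$ be the largest index $\le n$ with $\tau_l\ge\tau$. Then $w_n/2\le\tau_l\le2w_n$. For $l\le i<n$ we have $\tau_i\le2\tau e^{-(i-l)\eps/3}$, so \eqref{C2} and \eqref{ind} give $-C\eta\le\log(\lambda_n/\lambda_l)\le C/\beta$ at time $t$. Combining this with \eqref{near} and $N_l(T)=m/\tau_l$,
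\begin{equation}\label{two}
\frac m{C_1w_n}\le N_n\le\frac{C_2m}{w_n},\qquad C_1=C_1(B),\quad C_2=C_2(B,\beta).
\end{equation}
Let $t_1\le t_2$ and $\omega=w_n(t_1)/w_n(t_2)$. By \eqref{near} and \eqref{two}, for small $\eta$,
\begin{equation}\label{mono}
\frac{\lambda_n(t_1)}{\lambda_n(t_2)}\le\min\big(\omega^{C\eta},(C_1C_2)^2\omega^{-2}\big)\le1.01 .
\end{equation}
The last bound in \eqref{sums} gives $\lambda_l\le1.01\lambda_n$ in the same way, with $\omega=w_l/w_n$.

We now drop the index $n$ from $\lambda,N,w,\kappa$. By \eqref{mono}, $\Lambda\le2$, $h\le3$ and $\alpha\le6$. Fix $\mu\in[m,2m]$ and rescale $(\zeta,y)$ so that $\zeta(T)=1$. Since $Z_n$ is an average of these normalized functions, it suffices to estimate $\zeta$.

\emph{Step 2: times close to $T$.} Let $\tau^*=J\tau_n/B$. For $\tau\le\tau^*$ we have $\Lambda\ge e^{-4J}$ by \eqref{near}. Hence $I\le37m^2$ and $y'\le2e^{4J}m^2/\tau_n^2$. If $\tau^*\le T$, then
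\[
1\ge\int_{T-\tau^*}^T\frac yI\,dt\ge\frac{\tau^*y(T-\tau^*)}{37m^2}.
\]
If $\tau^*>T$, we use $y(0)=0$ instead. In both cases
\[
y(T)\le\frac{m^2}{\tau_n}\Big(\frac{37B}J+\frac{2Je^{4J}}B\Big)=\frac{e^{-10}m^2B}{\tau_n}.
\]
For $\tau\le\tau_n/B$ we have $h\ge e^{-5}$, so $I\ge e^{-10}m^2$ and $\zeta'\le B/\tau_n$. This proves the first bound in \eqref{ind}, which is trivial for larger $\tau$.

\emph{Step 3: decay in the past.} By \eqref{ODE},
\begin{equation}\label{int}
\zeta'(t)=\frac1{1+\mu^2\alpha(t)^2}\int_0^t\Big(\frac{\lambda(t)}{\lambda(t_1)}\Big)^2(b\lambda\zeta)(t_1)\,dt_1 .
\end{equation}
Suppose $0\le t_1<t_2$ and $w(t_1)=2w(t_2)$. Integrate \eqref{int} over $[t_1,t_2]$, using \eqref{mono} and the lower bound in \eqref{two}. This gives
\begin{equation}\label{double}
\zeta(t_2)\ge\Big(1+\frac{c_1m^2}{1+m^2\sup_{[t_1,t_2]}\alpha^2}\Big)\zeta(t_1),\qquad c_1=c_1(B)>0 .
\end{equation}
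Since $\alpha\le6$, the second bound in \eqref{ind} follows with $2^\beta=\min(2,1+c_1/37)$. This closes the induction.

\emph{Step 4: conclusion.} By \eqref{two}, $\Lambda\approx\kappa^{-2}$, and so $\kappa^{-4}\lesssim\alpha\lesssim\kappa^{-3}$. The factor in \eqref{double} therefore exceeds $2^{10}$ when $m$ and $\kappa(t_2)$ exceed a fixed constant. Thus $\zeta\le C\kappa^{-10}$. Inserting this in \eqref{int},
\[
\zeta'\le\frac{C\kappa^8}{m^2}\int_w^\infty\Big(\frac{\tilde w}{w}\Big)^4\frac{m^2}{\tilde w^2}\Big(\frac{\tau_n}{\tilde w}\Big)^{10}d\tilde w\le\frac C{\kappa^2w}.
\]
The bounds on $S_n$ and $A_n$ now follow from \eqref{C1}, \eqref{C2} and \eqref{sums}.
\end{proof}

\section{Estimates for the Linearized Operator}\label{Lin}

From now on $m\ge10^4C_0^2$. Define
\[
G_n(t)=\exp\Big(-\int_t^TN_n\Big),\qquad a_n=\eps N_nG_n^{0.9},\qquad |(v,\theta)|_n^2=|v|^2+\theta^2/N_n^2,
\]
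and let $\|\cdot\|_n$ be the corresponding $L^2$ norm. Proposition \ref{trap} gives
\begin{equation}\label{G}
G_n\le\kappa_n^{-m/C_0},\qquad a_n\le C\eps\kappa_n^{-2}w_n^{-1},\qquad |S_n|\le N_n/1000 .
\end{equation}
It also gives $|\log(N_{n+1}/N_n)|\le C\eps\kappa_n^{-2}$, and hence $\int_0^T|N_{n+1}-N_n|\le C\eps$. So, for small $\eps$ and $l\le n$,
\begin{equation}\label{slow}
a_l/a_n\ \text{ and }\ N_l/N_n\ \text{ lie between }2^{-(n-l)/16}\text{ and }2^{(n-l)/16}.
\end{equation}

\begin{proposition}\label{packet}
In a cascade, $|\nabla^iW_n(t,x)|_n\le Ca_n(t)\langle x\rangle^{-5}$ for $0\le i\le5$.
\end{proposition}

\begin{proof}
We drop $n$. Let $\zeta_0=\zeta(\cdot\,;0)$ and $\varsigma=\zeta_0'/(N\zeta_0)$. By \eqref{ODE},
\[
\varsigma'=N(b-\varsigma^2)+\tfrac32S\varsigma,\qquad \varsigma(0)=0 .
\]
By \eqref{C1}, \eqref{G} and comparison, $0.98\tanh(0.98\int_0^tN)\le\varsigma\le1.1$. Therefore
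\[
\zeta_0(t)\le2G^{0.98}\zeta_0(T),\qquad \zeta_0'\le1.1N\zeta_0 .
\]

For complex $\mu$ with $|\arg\mu|<\pi/4$ we have $|1+\mu^2\alpha^2|\ge1$. The Picard series for \eqref{ODE} then shows that $\zeta$ is holomorphic in $\mu$, with $|\zeta|\le\zeta_0$ and $|\zeta'|\le\zeta_0'$. By Cauchy's estimates, each $\mu$-derivative of $\zeta$ and of $\zeta'/N$ is $O(G^{0.98}\zeta_0(T))$ on $[m,2m]$.

For real $\mu$, the ratio $y/\zeta$ solves the Riccati equation $(y/\zeta)'=b\lambda(T)\Lambda^{-1}-(y/\zeta)^2/I$ and vanishes at $t=0$. So it increases with $I$, and
\[
\frac{\zeta'}\zeta\ge\frac{\zeta_0'/\zeta_0}{1+\mu^2\alpha^2}\ge\frac{\zeta_0'}{\zeta_0}-1.1N\mu^2\alpha^2 .
\]
Since $\int_0^TN\alpha^2\le C$, we get $\zeta(T;\mu)\ge\zeta_0(T)/C$ on $[m,2m]$.

It follows that $W=\eps G^{0.98}\big(NMF_1,\lambda(T)F_2\big)(t,M^{-1}x)$, where $F_1,F_2$ are bounded in the Schwartz class, uniformly in $t$ and $n$. Now $|M^{\pm1}|+\lambda(T)/\lambda\le C\kappa^2$. So the claim holds up to a factor $\kappa^{22}G^{0.08}$, and this is at most $1$ by \eqref{G}.
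\end{proof}

\section{Derivation of the law}\label{Laws}

Fix a cascade with last index $\un$, and consider \eqref{B} with the last background $(\lambda_\un,D,b)$. Put $r_n=2^{\un-n}$ and
\[
[\varphi]_n=r_n^{-d/2-1}\|\varphi\|_n+r_n^{3-d/2}\|\nabla^4\varphi\|_n .
\]
By Sobolev's inequality, $[\varphi]_n$ controls $r_n^{i-1}\sup|\nabla^i\varphi|_n$ for $i\le2$.

\begin{proposition}\label{model}
There are odd symmetric $H^\infty$ solutions $f_n=(v_n,\theta_n)$, $n\ge\un$, of \eqref{B} on $[0,T]$, with $f_\un=0$, that have the following properties. The backgrounds $(\lambda_n,D,b)$ with $\lambda_n=\lambda_\un-\partial_d\theta_n(t,0)$ prolong the cascade, and they satisfy \eqref{C2} with $\eta/2$ in place of $\eta$. Moreover
\begin{equation}\label{BS}
f_{n+1}-f_n=W_n^{r_n}+\varphi_n,\qquad \varphi_n|_{t=0}=0,\qquad [\varphi_n]_n\le\eps^{1/2}a_n .
\end{equation}
\end{proposition}

\begin{proof}
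Write $W_n$ for $W_n^{r_n}$, and introduce the total fields
\[
Y_n=(u_n,\Theta_n)=(A_\un x,-\lambda_\un x_d)+f_n .
\]
The function $\Theta_n$ is transported by $u_n$. By symmetry, the first-order Taylor polynomial of $Y_n$ at the origin is therefore $L_n=(A_nx,-\lambda_nx_d)$, with $A_n$ as in \eqref{A}.

Suppose $f_\un,\dots,f_n$ have been constructed. Let $f_{n+1}$ be the solution with data $f_n(0)+W_n(0)$. We work on an interval $[0,t^*]$ on which \eqref{BS} holds, and we improve that bound. Write $N=N_n$.

\emph{Step 1: the gradient.} Given $x$, choose $l\in[\un,n]$ such that $r_i\ge|x|$ for $\un\le i<l$ and $r_i<|x|$ for $l\le i<n$. Then
\[
\nabla Y_{n+1}(x)=\nabla L_l+\sum_{i<l}\big(\nabla(W_i+\varphi_i)(x)-\nabla(W_i+\varphi_i)(0)\big)+\sum_{l\le i\le n}\nabla(W_i+\varphi_i)(x).
\]
Measure the terms in $|\cdot|_n$, and recall that $N_i\le1.01N$. By Proposition \ref{packet}, $W_i$ contributes at most $C\eps N\min(|x|/r_i,r_i/|x|)$ for $i<n$, and $W_n$ at most $C\eps N$. By \eqref{BS}, \eqref{G} and \eqref{sums}, the $\varphi_i$ together contribute at most $C\eps^{1/2}N$. Proposition \ref{trap} controls $\nabla L_l$. For small $\eps$ we get
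\begin{equation}\label{grad}
|\nabla u_{n+1}|\le2C_0^2N/m,\qquad |\nabla\Theta_{n+1}|\le1.1N^2 .
\end{equation}
The same bounds hold for $Y_n$. Summing over scales with \eqref{slow}, we also have, for $l\le n+1$,
\begin{equation}\label{high}
\sup|\nabla^2f_l|_n\le Ca_nr_n^{-1},\qquad \|\nabla^3f_l\|_n\le Ca_nr_n^{d/2-2}.
\end{equation}

\emph{Step 2: the energy inequality.} Let $g=(v,\theta)$, with $\Div v=0$ and $g|_{t=0}=0$, solve
\begin{equation}\label{lin}
\partial_tg+u_{n+1}\cdot\nabla g+(\nabla\pi-b\theta\e,\ v\cdot\nabla\Theta)=\mathcal Bg+F,
\end{equation}
where $\Theta$ is $\Theta_n$ or $\Theta_{n+1}$. We allow finite families of such $g$, coupled through $\mathcal B$. Assume that $\|\mathcal Bg\|_n\le0.1N\|g\|_n$ and $\|F\|_n\le Ca_n^2\Xi$ for a constant $\Xi$. By \eqref{grad}, the terms $b\theta\e$ and $v\cdot\nabla\Theta$ contribute a growth rate of at most $(1.01+1.1)N/2$. The terms $D$ and $N'/N$ contribute less than $N/100$. Hence
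\[
\|g\|_n'\le1.2N\|g\|_n+C\eps^2N^2G_n^{1.8}\,\Xi .
\]
Since $G_n'=NG_n$ and $N(t_1)\le CN(t)$ for $t_1\le t$, integration gives
\begin{equation}\label{gron}
\|g\|_n\le C\eps^2NG_n^{1.8}\,\Xi\le C\eps a_n\Xi .
\end{equation}

In the next two steps, $\mathcal B$ consists of a fixed number of terms of the form $\nabla u\,g$ and of terms bounded by $C\eps N|g|_n$. We now fix $m$ so large, and then take $\eps$ so small, that \eqref{grad} implies the assumption on $\mathcal B$.

\emph{Step 3: the $L^2$ estimate.} The error $g=\varphi_n$ solves \eqref{lin} with $\Theta=\Theta_n$,
\[
\mathcal Bg=-(v\cdot\nabla u_n,0)-v\cdot\nabla W_n,\qquad
F=-(u_n-A_nx+W_n^v)\cdot\nabla W_n-W_n^v\cdot\nabla(Y_n-L_n).
\]
By Taylor's formula, \eqref{high} and Proposition \ref{packet}, $\|F\|_n\le Ca_n^2r_n^{d/2+1}$. So \eqref{gron} gives
\[
\|\varphi_n\|_n\le C\eps a_nr_n^{d/2+1}.
\]

\emph{Step 4: the $H^4$ estimate.} Differentiating the equation for $\varphi_n$ would lose a derivative of $Y_n$. We estimate instead the accumulated error
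\[
\Phi_{n+1}=\nabla^4\Big(f_{n+1}-\sum_{l=\un}^nW_l\Big).
\]
For $|\gamma|=4$, and with $f=f_{n+1}$, $Y=Y_{n+1}$, $u=u_{n+1}$,
\[
\partial_t\partial^\gamma f+u\cdot\nabla\partial^\gamma f+\partial^\gamma v\cdot\nabla Y+\sum_i\gamma_i\,\partial_iu\cdot\nabla\partial^{\gamma-e_i}f+(\nabla\partial^\gamma\pi-b\,\partial^\gamma\theta\,\e,0)=F_0 .
\]
Here $F_0$ is a sum of terms $\nabla^2v\,\nabla^3f$ and $\nabla^3v\,\nabla^2f$, so $\|F_0\|_n\le Ca_n^2r_n^{d/2-3}$ by \eqref{high}. The derivatives $\partial^\gamma W_l$ solve the same system with $L_l$ in place of $Y$ and with zero right side. Thus $\Phi_{n+1}$ solves \eqref{lin}, with source $F_0+\sum_lF_l$ and
\[
|F_l|_n\le C|u-A_lx|\,|\nabla^5W_l|_n+C|\nabla(Y-L_l)|_n|\nabla^4W_l|_n .
\]
Write $Y-L_l=(Y_l-L_l)+\sum_{i=l}^n(W_i+\varphi_i)$. By \eqref{high} at level $l$, \eqref{BS} and \eqref{slow},
\[
|\nabla(Y-L_l)|_n\le C2^{(n-l)/4}a_n\langle x/r_l\rangle,
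\]
and $|u-A_lx|$ is at most $|x|$ times this bound. Hence $\|F_l\|_n\le C2^{(n-l)/2}a_n^2r_l^{d/2-3}$. Since $d/2-3\le-\frac32$, the sum over $l$ is at most $Ca_n^2r_n^{d/2-3}$. So \eqref{gron} gives
\[
\|\Phi_{n+1}\|_n\le C\eps a_nr_n^{d/2-3}.
\]
The corresponding bound for $\Phi_n$ is known from the previous stage, and $\nabla^4\varphi_n=\Phi_{n+1}-\Phi_n$.

\emph{Step 5: the law.} We have shown that $[\varphi_n]_n\le C\eps a_n$. The constant depends only on $m$, since only \eqref{BS} was used from earlier stages. For small $\eps$ this improves \eqref{BS}. With \eqref{grad}, it follows that $f_{n+1}$ exists on $[0,T]$ and satisfies \eqref{BS} there. Finally, \eqref{centre} and \eqref{G} give
\[
\frac{\lambda_{n+1}}{\lambda_n}=1+\eps Z_n+O(\eps^{3/2}\kappa_n^{-2}),\qquad S_{n+1}-S_n=\eps Z_n'+O(\eps^{3/2}\kappa_n^{-2}w_n^{-1}).
\]
Since $\eta=\eps^{1/4}$, this is \eqref{C2} with $\eta/2$.
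\end{proof}

\section{Acoustic Estimates}\label{Acoustic}

In the rest of the paper $0<\delta\le\frac12$ and $N=(\tau+\delta)^{-1}$. The letter $P$ denotes a quantity $\delta^{-C}$ that may change from line to line. Note that $N\geq1$ and $\exp(C\int_0^TN)\le P$.

\begin{proposition}\label{H3}
Let $U\in U_*+C([0,t^*];H^\infty)$, $t^*\le T$, solve \eqref{E} with $(p,\sigma)$ in a fixed compact subset of $\mathcal O$. Assume that
\begin{equation}\label{Lip}
|\nabla p|+|\Div u|\le C,\qquad |\nabla u|\le CN,\qquad |\nabla\sigma|\le CN^2 .
\end{equation}
Assume also that $|\nabla(p-\bar p)|\le C/N$ for some function $\bar p$ with $\|\bar p-p_*\|_{H^3}\le H$. Then
\[
\|U(t)-U_*\|_{H^3}\le P\Big(\|U(0)-U_*\|_{H^3}+\sup_{[0,t^*]}\|U-U_*\|+H\Big).
\]
\end{proposition}

\begin{proof}
Let $\mathcal X=\|\nabla^3(p,u)\|+N^{-1}\|\nabla^3\sigma\|$. Call a term \emph{negligible} if its $L^2$ norm is at most $P\|\nabla U\|_{H^1}$. This covers every product of derivatives of $U$ in which at most one factor has order two and the others have order one. By interpolation, a negligible term is bounded by an arbitrarily small multiple of $\mathcal X$ plus $P\|U-U_*\|$.

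Let $\mathcal L(q,\psi)=(K\Div\psi,V\nabla q)$, so that $D_t(p,u)+\mathcal L(p,u)=0$. Define
\[
(q_3,\psi_3)=\mathcal L^3(p,u),\qquad \Omega_\gamma=\curl(\rho\,\partial^\gamma u)\quad(|\gamma|=2),
\]
\[
\mathcal I^2=\int\frac{q_3^2}K+\frac{|\psi_3|^2}V+\sum_{|\gamma|=2}|\Omega_\gamma|^2+\frac{|\nabla^3\sigma|^2}{N^2}.
\]
Up to negligible terms, $q_3=K^2V\Delta\Div u$, $\psi_3=KV^2\nabla\Delta p$ and $\Omega_\gamma=\rho\,\partial^\gamma\curl u$. So $\mathcal I$ and $\mathcal X$ control each other, up to $P\|U-U_*\|$. We will use the Gagliardo--Nirenberg inequality $\|\nabla^2g\|_4^2\le C\|\nabla g\|_\infty\|\nabla^3g\|$.

\emph{The acoustic part.} We have
\[
(D_t+\mathcal L)(q_3,\psi_3)=\sum_{i=0}^2\mathcal L^i[D_t,\mathcal L]\mathcal L^{2-i}(p,u),
\]
and $\mathcal L$ is skew-symmetric for the weights $(1/K,1/V)$. Because $D_t\sigma=0$ and $D_tp=-K\Div u$, the commutator $[D_t,\mathcal L]$ is a first-order operator whose coefficients are smooth functions of $(p,\sigma)$ times $\nabla u$. Each term on the right therefore contains four derivatives in total, a derivative of $u$ as one factor, and a derivative of $(p,u)$ as another. Terms with a third factor are negligible. The others have norm at most $C\|\nabla(p,u)\|_\infty\|\nabla^3(p,u)\|\le CN\mathcal X$.

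\emph{The entropy.} The usual commutator estimate gives
\[
\|D_t\nabla^3\sigma\|\le C\|\nabla u\|_\infty\|\nabla^3\sigma\|+C\|\nabla\sigma\|_\infty\|\nabla^3u\|\le CN^2\mathcal X .
\]

\emph{The vorticity.} For $|\gamma|=2$,
\[
D_t(\rho\,\partial^\gamma u)=-\nabla\partial^\gamma p-\sum_{0<\iota\le\gamma}\binom\gamma\iota\rho\,\partial^\iota V\,\nabla\partial^{\gamma-\iota}p-\rho[\partial^\gamma,u\cdot\nabla]u-\rho\Div u\,\partial^\gamma u .
\]
Take the curl. The first term disappears, and in the sum the curl falls only on $\rho\,\partial^\iota V$. So, up to negligible terms and bounded coefficients, $D_t\Omega_\gamma$ consists of
\[
\nabla u\,\nabla^3u,\qquad \nabla^2u\,\nabla^2u,\qquad \nabla^3(p,\sigma)\,\nabla p,\qquad \nabla^2(p,\sigma)\,\nabla^2p .
\]
All of these except $\nabla^2\sigma\,\nabla^2p$ have norm at most $CN\mathcal X$. For that term, write $p=(p-\bar p)+\bar p$ to get
\[
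\|\nabla^2\sigma\|_4^2\le CN^3\mathcal X,\qquad \|\nabla^2p\|_4^2\le C(\mathcal X/N+H).
\]
Hence $\|\nabla^2\sigma\,\nabla^2p\|\le CN\mathcal X+PH$.

Since $D_tK$, $D_tV$ and $\Div u$ are bounded, we conclude that $\mathcal I'\le CN\mathcal I+P(\|U-U_*\|+H)$. Gr\"onwall's inequality completes the proof.
\end{proof}

\section{Final Energy Estimates}\label{Final}

We prove Theorem \ref{Stab} by induction on $j$. Write $\bar U=U^{j-1}$, $\delta=\delta_j$, $\ell=\ell_j$ and $Y=\ell^{d/2+1}$. Let $\bar X(t)$ be the central trajectory of $\bar U$, and let $(\lambda,D,b)$ and $A$ denote its background. By (c), or by taking $k$ large when $j=1$,
\begin{equation}\label{H}
H:=1+\sup_t\|\bar U-U_*\|_{H^3}\le\ell^{-1/16}.
\end{equation}
By (b) and \eqref{sums}, $\bar U$ satisfies \eqref{Lip} with constants independent of $j$ and $k$. Its values lie as close as we wish to those of $U^0$ when $k$ is large. Since $P$ does not depend on $k$, any positive power of $\ell$ beats $P$ for large $k$, uniformly in $j$.

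\subsection{The approximate solution}

Apply Proposition \ref{model} with $\un=n_{j-1}$. Let $n_j$ be the first index with $\tau_{n_j}\le\delta$, and let $f=f_{n_j}$, with pressure $\pi_f$. In the variable $z=x-\bar X(t)$, define
\[
(v,\theta)=(v^j,\theta^j)=\ell f(t,z/\ell),\qquad \pi=\ell^2\pi_f(t,z/\ell).
\]
The bounds on $\nabla v^j$ and $\nabla\theta^j$ in (b) follow from \eqref{BS}, Proposition \ref{packet} and \eqref{G}. Lemma \ref{weights} gives $\|(v,\theta)\|_\infty\le P\ell$ and
\begin{equation}\label{vb}
\ell^i\|\nabla^i(v,\theta)\|\le PY\ \ (i\le4),\qquad
\big\||z|^{1/2}(v,\theta,\nabla\pi)\big\|+\big\||z|^{3/2}\nabla(v,\theta)\big\|\le PY\ell^{1/2}.
\end{equation}

A subscript $c$ denotes the value of a function of $\bar U$ and $\nabla\bar U$ at $(t,\bar X(t))$. Since $H^2\subset C^{1/2}$,
\begin{equation}\label{taylor}
|\nabla\bar U-(\nabla\bar U)_c|\le CH|z|^{1/2},\qquad |\bar u-\bar X'-Az|\le CH|z|^{3/2},\qquad |\bar U-\bar U_c|\le P|z|^{1/2}.
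\end{equation}
By \eqref{E}, $\|\partial_t\bar U\|_{H^2}\le PH$. Agmon's inequality $\|g\|_\infty^2\le C\|g\|_{H^1}\|g\|_{H^2}$ then shows that $(\nabla\bar U)_c$ is $\frac12$-H\"older in time, with constant $PH$.

We need a small acoustic correction. Put
\[
g_1=-\frac{v\cdot(\nabla\bar p)_c+\theta\,(K_\sigma\Div\bar u)_c}{K_c},\qquad g_2=\frac{\nabla\pi}{V_c},\qquad g=(g_1,g_2),
\]
regarded as functions of $(t,z)$. By Lemma \ref{weights},
\[
\ell^i\|\nabla^ig\|\le PY\ \ (i\le2),\qquad \big\||z|^{1/2}g\big\|\le PY\ell^{1/2},\qquad \|g(t)-g(t_1)\|\le PHY|t-t_1|^{1/2}.
\]
Extend $g$ to be constant in time on each side of $[0,T]$. Obtain $\tilde g$ from $g$ by mollifying in time at scale $\ell^{1/4}$ and smoothly removing the frequencies $|\xi|\lesssim\ell^{-3/4}$. Hardy's inequality $\||\xi|^{-1/2}\hat g\|\le C\||z|^{1/2}g\|$ controls the part that was removed, so
\begin{equation}\label{gg}
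\|g-\tilde g\|\le PHY\ell^{1/8}.
\end{equation}
Define $q=\Delta^{-1}\Div\tilde g_2$ and $\psi=\nabla\Delta^{-1}\tilde g_1$. Then $\nabla q=\til g_2$ and $\Div\psi=\tilde g_1$. Singular integrals are bounded on $L^2(|z|dz)$, since $|z|$ is an $A_2$ weight \cite{Stein}. Therefore
\begin{equation}\label{corr}
\begin{gathered}
\|(q,\psi)\|+\|\partial_t(q,\psi)\|+\big\||z|^{1/2}\nabla(q,\psi)\big\|\le PY\ell^{1/2},\qquad \|\nabla^i(q,\psi)\|\le PY\ell^{1-i}\ \ (1\le i\le3),\\
\|(q,\psi)\|_\infty\le P\ell^{7/4},\qquad \|\nabla(q,\psi)\|_\infty\le P\ell ,
\end{gathered}
\end{equation}
where $\partial_t$ is taken at fixed $z$. The approximate solution is
\[
U^a=(\bar p+q,\ \bar u+v+\psi,\ \bar\sigma+\theta).
\]
It satisfies \eqref{Lip}, by \eqref{sums} and \eqref{corr}.

\begin{lemma}\label{res}
The residual $\mathcal F$ of $U^a$ in \eqref{E} satisfies $\|\mathcal F\|\le PY\ell^{1/16}$.
\end{lemma}

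\begin{proof}
Let $\tilde u=\bar u-\bar X'-Az$ and $D^a=\partial_t+(u^a-\bar X')\cdot\nabla$, with $\partial_t$ at fixed $z$. Using \eqref{E} for $\bar U$ and \eqref{B} for $(v,\theta)$, we find
\begin{align*}
\mathcal F_\sigma&=\tilde u\cdot\nabla\theta+v\cdot(\nabla\bar\sigma+\lambda\e)+\psi\cdot\nabla\sigma^a,\\
\mathcal F_u&=\tilde u\cdot\nabla v+v\cdot(\nabla\bar u-A)+\psi\cdot\nabla(\bar u+v)+D^a\psi+\big[(V^a-\bar V)\nabla\bar p+b\theta\e\big]+\big[V^a\nabla q-\nabla\pi\big],\\
\mathcal F_p&=D^aq+\psi\cdot\nabla\bar p+\big[v\cdot\nabla\bar p+(K^a-\bar K)\Div\bar u+K^a\Div\psi\big].
\end{align*}
In each bracket, freeze the coefficients at the centre, linearize in $\theta$, drop the dependence of $V^a,K^a$ on $q$, and replace $\tilde g$ by $g$. The result is zero, by the definitions of $b$, $g_1$ and $g_2$. With \eqref{taylor} this gives
\begin{align*}
|\mathcal F|\le{}&PH\Big(|z|^{1/2}|(v,\theta)|+|z|^{3/2}|\nabla(v,\theta)|+|z|^{1/2}|\nabla(q,\psi)|\Big)\\
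&+P\Big(\ell|\theta|+\ell|\nabla(q,\psi)|+|(q,\psi)|+|\partial_t(q,\psi)|+|g-\tilde g|\Big).
\end{align*}
By \eqref{vb}, \eqref{gg} and \eqref{corr}, $\|\mathcal F\|\le PHY\ell^{1/8}$. Now use \eqref{H}.
\end{proof}

\subsection{Bound on the remainder}

Let $U=U^j$ solve \eqref{E} with data $\bar U(0)+(0,0,\theta(0))$, and put $\dot U=U-U^a$. Since $v(0)=0$, we have $\dot U(0)=-(q,\psi,0)(0)$. We work on an interval on which
\begin{equation}\label{BS2}
\|\dot U\|_{W^{1,\infty}}\le\ell^{1/200}.
\end{equation}
There $U$ satisfies \eqref{Lip}, and $|\nabla(p-\bar p)|\le\delta\le1/N$. The difference solves
\begin{align*}
D_t\dot p+K\Div\dot u&=-\dot u\cdot\nabla p^a-(K-K^a)\Div u^a-\mathcal F_p,\\
D_t\dot u+V\nabla\dot p&=-\dot u\cdot\nabla u^a-(V-V^a)\nabla p^a-\mathcal F_u,\\
D_t\dot\sigma&=-\dot u\cdot\nabla\sigma^a-\mathcal F_\sigma .
\end{align*}
By \eqref{Lip}, the energy $\int\dot p^2/K+|\dot u|^2/V+\dot\sigma^2/N^2$ grows at a rate of at most $CN$, apart from the source. Lemma \ref{res} and \eqref{corr} therefore give
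\[
\|\dot U\|\le PY\ell^{1/16}.
\]
Next, $H\le\ell^{-1/2}\le Y\ell^{-3}$. So Proposition \ref{H3}, \eqref{vb} and \eqref{corr} give
\begin{equation}\label{H3b}
\|U-U_*\|_{H^3}+\|\dot U\|_{H^3}\le PY\ell^{-3}\le P\ell^{-1}.
\end{equation}
We interpolate between these two bounds. The weight on the $L^2$ norm is $1-(d+2)/6\ge1/6$ for $\|\nabla\dot U\|_\infty$, and $1-d/6$ for $\|\dot U\|_\infty$. Hence
\begin{equation}\label{small}
\|\nabla\dot U\|_\infty+\ell^{-1}\|\dot U\|_\infty\le P\ell^{1/96}.
\end{equation}
For large $k$ this improves \eqref{BS2}. Thus $U$ exists on $[0,T]$. Statement (b) holds with $\mathcal E^j=(q,\psi,0)+\dot U$, and (c) follows from \eqref{H3b}.

\subsection{The new background and the initial data}

Let $X$ be the central trajectory of $U$. Since $v=0$ at $z=0$,
\[
|X'-\bar X'|\le CN|X-\bar X|+P\ell^{1+1/96},\qquad\text{so}\qquad |X-\bar X|\le P\ell^{1+1/96}.
\]
Combine this with \eqref{taylor}, \eqref{small} and $\|\nabla^2(v,\theta)\|_\infty\le P/\ell$. It follows that $\lambda,S,D,b$ for $U$ differ by at most $P\ell^{1/96}$ from those of the model background with index $n_j$. We replace the model background by that of $U$. Since $\kappa_{n_j-1}^{-2}\ge\delta^2/C$, the factor $\frac12$ in Proposition \ref{model} leaves room for this change in \eqref{C2}. The changes in $D$ and $b$ have a small sum over $j$, so \eqref{C1} follows from \eqref{base}. This proves (a).

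It remains to prove (d). By Proposition \ref{packet} and \eqref{G} at $t=0$, the $n$th packet contributes at most $C\eps\tau_n^2(\ell r_n)^{d/2+1-s}$ to $\|\theta^j(0)\|_{H^s}$, for $0\le s\le4$. Since $n_j\le C\log(1/\delta)$, we have $\ell r_n\ge\delta^{k+C_3}$, with $C_3$ independent of $j$ and $k$. For $j\ge2$, $\sum_{n\ge n_{j-1}}\eps\tau_n^2\le C\delta_{j-1}^2=C\delta^{1/16}$. So (d) holds with
\[
s=\frac d2+1+\frac1{32(k+C_3)} .
\]
This completes the proof of Theorem \ref{Stab}. \qed

\subsection{Proof of Theorem \ref{Main}}

By (d), $\theta_0=\sum_j\theta^j(0)\in H^s$. By (b), the sequences $U^j$, $\nabla p^j$ and $\Div u^j$ converge uniformly on $[0,T]\times\R^d$. This gives (i) for the limit $U$. For $j\ge2$, (b) also gives
\begin{equation}\label{tail}
\tau\|\nabla(u^j-u^{j-1})\|_\infty+\tau^2\|\nabla(\sigma^j-\sigma^{j-1})\|_\infty\le C\delta_j^{1/16}\tau^{-2}.
\end{equation}
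So $U^j\to U$ in $C^1$ on $[0,T_1]\times\R^d$ for every $T_1<T$, and $U$ solves \eqref{E}. By uniqueness it agrees with the $H^s$ solution. By the continuation criterion, that solution exists on $[0,T)$.

The bounds $\|\nabla u\|_\infty\le C/\tau$ and $\|\nabla\sigma\|_\infty\le C/\tau^2$ follow from (b) and \eqref{sums}. On the central trajectory of $U^j$, Proposition \ref{trap} gives
\[
|\nabla\sigma^j|=\lambda_{n_j}\ge(m/C_0)^2(\tau+2\delta_j)^{-2}.
\]
There $|V_\sigma|$ is bounded below, because $b\ge0.99$ and $\nabla p^j$ is bounded. Letting $j\to\infty$, we obtain the stated rates for $\nabla\sigma$ and $\nabla\rho$. In particular, the lifespan is $T$.

Finally, interpolate between \eqref{tail} and the $C^{1/2}$ bound on $\nabla u^j$ given by (c), and sum over $j$. This gives $\|\nabla u\|_{C^\vartheta}\le C\tau^{-3}$ for some small $\vartheta>0$. We use the standard inequality
\[
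\|\nabla u\|_\infty\le C\|u\|_\infty+C\big(1+\|\Div u\|_\infty+\|\curl u\|_\infty\big)\log\big(e+\|\nabla u\|_{C^\vartheta}\big).
\]
If $\curl u$ were bounded, $\|\nabla u\|_\infty$ would be integrable on $[0,T)$. Then $\nabla\sigma$ would be bounded, which is false. \qed

\appendix
\section{Appendix: Weighted Bounds}

\begin{lemma}\label{weights}
Let $f=(v,\theta)=f_n$ be a solution from Proposition \ref{model}, with $\tau_n\approx\delta$, and let $\pi$ be its pressure. Let $A$ and $b$ be the coefficients in \eqref{B}. Then
\[
\|f\|_{H^4}+\|\nabla\pi\|_{H^2}+\|\langle x\rangle^{1/2}(f,\nabla\pi)\|+\|\langle x\rangle^{3/2}\nabla f\|+\|\partial_tf\|\le P,
\]
\[
\|\nabla\pi(t)-\nabla\pi(t_1)\|\le P\big(|t-t_1|+|A(t)-A(t_1)|+|b(t)-b(t_1)|\big).
\]
\end{lemma}

\begin{proof}
We have $n\le C\log(1/\delta)$, so $r_n^{-1}\le P$. The $H^4$ bound then follows from \eqref{BS} and Proposition \ref{packet}. Put $u=Ax+v$. By Proposition \ref{trap} and \eqref{grad}, $|A|+|\nabla v|\le CN$, $|u|\le CN|x|$ and $\lambda_\un\le CN^2$.

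Let $Q=\nabla\Delta^{-1}\Div$. Since $\Div v=0$, for any vector field $\psi$ we have
\begin{equation}\label{Q}
Q(v\cdot\nabla\psi)=Q(\psi\cdot\nabla v+v\Div\psi).
\end{equation}
Also $\Div(Ax\cdot\nabla v)=\Div(Av)$, so
\begin{equation}\label{pi}
\nabla\pi=Q(b\theta\e-2Av-v\cdot\nabla v).
\end{equation}
This gives the $H^2$ bound on $\nabla\pi$.

Let $\Gamma$ range over $1$, $\partial_i$ and $x_l\partial_i$, and put
\[
\mathcal W^2=\sum_\Gamma\int\big(|\Gamma v|^2+|\Gamma\theta|^2/N^2\big)\langle x\rangle\,dx .
\]
The operators $Q$ and $[\Gamma,Q]$ are smooth homogeneous multipliers of order zero. They are therefore bounded on $L^2(\langle x\rangle dx)$ \cite{Stein}. Apply $\Gamma$ to \eqref{pi}. The only term with two derivatives of $v$ is $Q(v\cdot\nabla\Gamma v)$. We treat it by \eqref{Q}, using $|\Div\Gamma v|\le|\nabla v|\le CN$. Hence
\[
\|\langle x\rangle^{1/2}\Gamma\nabla\pi\|\le CN\mathcal W .
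\]
Moreover $|[\Gamma,u\cdot\nabla]g|\le CN\langle x\rangle|\nabla g|$ for any $g$, and $|u\cdot\nabla\langle x\rangle|\le CN\langle x\rangle$. Applying $\Gamma$ to \eqref{B} therefore gives $\mathcal W'\le CN\mathcal W$. Since $\mathcal W(0)\le P$ by Proposition \ref{packet}, we get $\mathcal W\le P$. This proves the weighted bounds, and \eqref{B} then bounds $\partial_tf$.

For the last claim, take the difference of \eqref{pi} at the two times, and use \eqref{Q} with $\psi=v(t)-v(t_1)$.
\end{proof}

\end{document}
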